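# Distances and mixing in the giant are almost local

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local convergence describes the bounded neighbourhoods of a sparse random graph, while typical distances and mixing times are decided at radius of order $\log n$. Van der Hofstad showed that the size of the giant is 'almost local', and asked for a general result of this kind for logarithmic distances.

We prove such a result, and a second one for mixing times. We assume that the giant survives the deletion of $o(n)$ vertices, that small subgraphs are hyperfinite, and that the local limit has subexponential weak colouring numbers. The last condition covers trees, trees with clustering, planar graphs and minor-free graphs. No independence is assumed. Then typical distances, with arbitrary edge lengths, are asymptotically at most $(\log n)/\gamma$, with equality after deleting $o(n)$ vertices. Under moment conditions, random walk from a typical vertex has cutoff at time $(\log n)/h$. Both $\gamma$ and $h$ depend only on the local limit. We apply these results to graphs with clustering, to percolation, and to random maps of high genus.

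## 1. Introduction

Let $G_n$ be a random graph on $n$ vertices that converges locally to a rooted graph $(G,o)$. Van der Hofstad [21] identified the extra condition under which the proportion of vertices in the largest component $\mathscr C_{\max}$ converges to the survival probability of $(G,o)$. In [21, Section 4], he asks which other properties are *almost local* in this sense, and singles out *typical distances*.

The expected answer is easy to guess. If balls in $G$ grow like $e^{\gamma r}$, and random walk on $G$ gains entropy at rate $h$, then for typical vertices $o_1,o_2$ of the giant one expects
$$
\operatorname{dist}(o_1,o_2)\approx\frac{\log n}{\gamma},\qquad t_{\rm mix}(o_1)\approx\frac{\log n}{h}.\tag{1.1}
$$
For irregular graphs, these formulas have been proved model by model. See [8, 22, 23] for distances and [7, 19, 31] for mixing. In these works, the limit has an underlying tree structure. Lions [26] recently proved the first formula for triangulations of high genus, whose limit is planar, by a long-term exploration of that model.

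This paper derives (1.1) from general conditions that make no reference to the law of $G_n$. Some care is needed in the statement. The local limit does not see $o(n)$ vertices, and these can carry shortcuts. We therefore determine the *largest* typical distance that can be obtained by deleting $o(n)$ vertices. For the mixing time, no deletion is needed.

Both results follow from one counting inequality for small sets of vertices. It carries the growth seen at a single bounded radius all the way to linear size, and replaces the usual coupling to a branching process.

## 2. Asymptotics of distances and mixing in the giant

In Section 2.1, we introduce our conditions, and in Section 2.2, we state the main results. In Section 2.3, we prove the counting inequality. Sections 2.4 and 2.5 treat distances and mixing, respectively.

**Notation.** Graphs are locally finite, and may have loops and multiple edges. Every edge has a length in $(0,\infty)$. We write $\operatorname{dist}$ for the length of a shortest path and $B_r(v)$ for the closed ball. Unit lengths give the graph distance, and general lengths give first passage percolation. The set of vertices within $k$ *edges* of $A$ is $N_k(A)$. We write $G-S$ for $G$ with the vertices in $S$ deleted, and balls around deleted vertices are empty. Random sets $S_n\subseteq V(G_n)$ are *negligible* when $|S_n|/n\xrightarrow{\mathbb P}0$. We abbreviate 'with probability tending to one' by whp.

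### 2.1. Local convergence and three conditions

Throughout, $G_n$ with its edge lengths converges locally in probability to $(G,o)\sim\mu$, and $\zeta=\mu(|G|=\infty)>0$. The law $\mu$ is unimodular, so a property that holds a.s. at the root holds a.s. at every vertex [2].

For all $k$ and $\varepsilon>0$, there is a $\delta>0$ such that whp
$$
|N_k(A)|\le\varepsilon n\quad\text{for all }A\text{ with }|A|\le\delta n.\tag{2.1}
$$
Indeed, for large $M$, whp at most $\varepsilon n/2$ vertices have $|N_{2k}(v)|>M$, and at most $M|A|$ of the others lie in $N_k(A)$. In particular, negligible sets do not affect the limit.

Our first condition concerns large sets:

**Condition 2.1 (Stable giant).** For all negligible $S_n$, we have $|\mathscr C_{\max}(G_n-S_n)|/n\xrightarrow{\mathbb P}\zeta$.

This asks that the criterion of [21, Theorem 2.2] holds after every negligible deletion. The proportion of vertices in components of size at least $k$ converges to $\mu(|G|\ge k)$, which decreases to $\zeta$. Thus, under Condition 2.1, all other components have size $o_{\mathbb P}(n)$, and the local limit of $\mathscr C_{\max}$ is $\mu$ conditioned on $|G|=\infty$.

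The second condition says that small sets are hyperfinite:

**Condition 2.2 (No small expanders).** For every $\varepsilon>0$, there are $\delta>0$ and $K$ such that whp there is a set $Y_n$ of at most $\varepsilon n$ vertices with the following property. Every $A\subseteq V(G_n)\setminus Y_n$ with $|A|\le\delta n$ contains a set $Z$ with $|Z|\le\varepsilon|A|$ such that all components of $G_n[A\setminus Z]$ have at most $K$ vertices.

This condition passes to spanning subgraphs. In our examples, it follows from a first-moment bound.

The third condition involves only the limit. Given a linear order on a finite graph $F$, let $\mathcal W_k(x)$ be the set of $z$ for which there is a path of at most $k$ edges from $x$ to $z$ whose smallest vertex is $z$. The *weak colouring number* $\operatorname{wcol}_k(F)$ of Kierstead and Yang [24] is the minimum of $\max_x|\mathcal W_k(x)|$ over all orders.

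**Condition 2.3 (Tame limit).** There are a function $f$ with $\log f(k)=o(k)$, and a measurable function $w(v)=w(G,v)\in[1,\infty)$, such that a.s.
$$
\operatorname{wcol}_k(F)\le f(k)\max_{v\in F}w(v)\qquad\text{for all $k$ and all finite subgraphs }F\subseteq G.
$$

**Lemma 2.4 (Examples of tame limits).** *Condition 2.3 holds in each of the following cases.*

*(a) For some $t$, a.s. $G$ has no $K_t$ minor. Then we can take $w=1$.*

*(b) For some integer $\rho$, a.s. there is a tree $T$ with $V(G)\subseteq V(T)$ such that the graph distances of $G$ and $T$ agree on $V(G)$ up to a factor $\rho$. Then we can take $w(v)=|N_{2\rho^2}(v)|$.*

*Proof.* Part (a) follows from the polynomial bound on $\operatorname{wcol}_k$ for $K_t$-minor-free graphs in [20].

For (b), root $T$ and order $F$ by depth. Let $z\in\mathcal W_k(x)$, and replace each edge of the witnessing path by its path in $T$. The resulting walk has at most $\rho k$ steps, and stays at depth at least $\operatorname{depth}(z)-\rho$. It visits the last common ancestor of $x$ and $z$. Hence $z$ is within $T$-distance $\rho$ of one of the $\rho k+1$ nearest ancestors of $x$, counting $x$ itself. Two such vertices $z$ belonging to the same ancestor are within $2\rho^2$ edges in $G$. Thus, we can take $f(k)=\rho k+1$. ∎

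### 2.2. The main results

We first define the growth rate. A *rule* is a Borel set $S$ of rooted graphs. It selects the vertices $v$ with $(G,v)\in S$, and we denote the selected set by $S$ as well. Its *density* is $\mu(o\in S)$. Put
$$
\operatorname{gr}(S)=\limsup_{r\to\infty}\frac1r\log\operatorname*{ess\,sup}|B_r^{G-S}(o)|,\qquad g(\varepsilon)=\inf_{\mu(o\in S)\le\varepsilon}\operatorname{gr}(S),\qquad \gamma=\lim_{\varepsilon\downarrow0}g(\varepsilon).
$$
We call $\gamma=\gamma(\mu)$ the *essential growth rate*. It is the growth that cannot be destroyed by removing a small density of vertices. Corollary 2.12 below identifies it with the growth rate of $\mathbb E|B_r(o)|$ under a moment condition.

Let $o_1,o_2$ be independent uniform vertices of $\mathscr C_{\max}$, chosen after any sets $S_n$. Our first main result is as follows:

**Theorem 2.5 (Typical distances are almost local).** *Assume Conditions 2.1–2.3. Then $\gamma\in(0,\infty]$, and the following hold.*

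*(a) For all negligible $S_n$, including $S_n=\varnothing$, and all $\varepsilon>0$, whp*
$$\operatorname{dist}_{G_n-S_n}(o_1,o_2)\le(1/\gamma+\varepsilon)\log n.$$

*(b) There are negligible $S_n$ such that $\operatorname{dist}_{G_n-S_n}(o_1,o_2)/\log n\xrightarrow{\mathbb P}1/\gamma$.*

*Consequently, $\operatorname{dist}_{G_n}(o_1,o_2)/\log n\xrightarrow{\mathbb P}1/\gamma$ if and only if every negligible deletion changes this distance by $o_{\mathbb P}(\log n)$.*

Next, let $P$ be the kernel of the lazy simple random walk $(X_t)$, which holds with probability $1/2$. Let $\pi$ be its stationary law on $\mathscr C_{\max}$, and put
$$t_{\rm mix}(v,a)=\min\{t:\|P^t(v,\cdot)-\pi\|_{\rm TV}\le a\}.$$
We write $\widehat{\mathbb P}$ and $\widehat{\mathbb E}$ for the walk on $G$ from $o$, where $\mu$ is conditioned on $|G|=\infty$ and biased by $\deg(o)$. The *asymptotic entropy* [5] is
$$
h=h(\mu)=\lim_{r\to\infty}\frac1r\,\widehat{\mathbb E}\big[-\log P^r(o,X_r)\big].
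$$

**Theorem 2.6 (The mixing time is almost local).** *Assume Conditions 2.1–2.3, with unit lengths. Let $D_n$ be the degree of a uniform vertex of $G_n$. Assume that $D_n\log D_n$ is uniformly integrable and that $\mathbb E_\mu[\deg(o)\log w(o)]<\infty$. Then $h\in(0,\infty)$ and, for every $a\in(0,1)$,*
$$
\frac{t_{\rm mix}(o_1,a)}{\log n}\xrightarrow{\mathbb P}\frac1h.
$$

### 2.3. Large sets and small sets

For $\Delta\ge2$, let $S_\Delta$ be the rule that selects the vertices having degree at least $\Delta$ or an incident edge of length outside $(1/\Delta,\Delta)$. Its density vanishes as $\Delta\to\infty$, and $\operatorname{gr}(S_\Delta)<\infty$. In particular, $g(\varepsilon)$ is finite.

**Lemma 2.7 (Lifting a rule).** *For every rule $S$, there are $S_n\subseteq V(G_n)$ such that $(G_n,S_n)$ converges locally in probability to $(G,S)$. If $S\supseteq S_\Delta$, then we can take $S_n\supseteq S_\Delta(G_n)$.*

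*Proof.* Choose $\mu$-continuity sets $S^j$ with $\sum_j\mu(S^j\triangle S)<\infty$. By continuous mapping, $(G_n,S^j)$ converges to $(G,S^j)$ for each $j$. By Borel–Cantelli, a.s. $S^j$ eventually agrees with $S$ at each vertex of $G$. Take $S_n=S^{j(n)}(G_n)$, with $j(n)\to\infty$ slowly. For the last claim, $\{o\in S_\Delta\setminus S\}$ is a closed null set of marked graphs. Hence $S_\Delta(G_n)\setminus S_n$ is negligible, and can be added to $S_n$. ∎

We call these sets the *lifts* of $S$. We next show that large sets are close to each other:

**Lemma 2.8 (Large sets).** *Assume Condition 2.1. For every $\varepsilon>0$, there are $\delta>0$ and $K$ such that, with probability at least $1-\varepsilon-o(1)$, all $A,A'\subseteq\mathscr C_{\max}$ of size at least $\varepsilon n$ satisfy the following:*

*(a) no set of at most $\delta n$ vertices meets every path from $A$ to $A'$;*

*(b) $\operatorname{dist}(A,A')\le K$.*

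*Proof.* By a diagonal argument, Condition 2.1 gives a $\delta$ such that, with the stated probability, deleting any $\delta n$ vertices leaves a component that misses fewer than $\varepsilon n$ vertices of $\mathscr C_{\max}$. This component meets both $A$ and $A'$, which proves (a).

For (b), choose $\Delta$ such that whp $|S_\Delta(G_n)|\le\delta n/2$. In $G_n-S_\Delta$, one of the first $\lceil2/\delta\rceil$ spheres around $A\setminus S_\Delta$, counted in edges, has at most $\delta n/2$ vertices. By (a), this sphere and $S_\Delta$ together do not separate $A$ from $A'$. Hence $\operatorname{dist}(A,A')\le\Delta\lceil2/\delta\rceil$. ∎

We now come to the counting inequality. A *cost* is a function $c\colon V\times V\to[0,\infty]$ with
$$
\#\{x:c(x,z)\le u\}\le e^u\qquad\text{for all }z\text{ and }u\ge0.
$$
A walk from $x$ to $y$, possibly with holding steps, is *$L$-tight* if $c(x,z)+c(y,z)\le L$ for every vertex $z$ on it.

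**Lemma 2.9 (Counting tight pairs).** *Let $\operatorname{wcol}_k(F)\le W$ and $A,A'\subseteq V(F)$. The number of pairs in $A\times A'$ joined in $F$ by an $L$-tight walk of at most $k$ steps is at most*
$$(L+2)\,e^{(L+1)/2}\,W\sqrt{|A||A'|}.$$

*Proof.* Fix an optimal order. For $s\in\{0,\dots,\lceil L\rceil\}$, put
$$
\begin{aligned}
\alpha_s(z)&=\#\{x\in A:z\in\mathcal W_k(x),\ c(x,z)\le s\},\\
\beta_s(z)&=\#\{y\in A':z\in\mathcal W_k(y),\ c(y,z)\le L+1-s\}.
\end{aligned}
$$
Given a tight walk from $x$ to $y$, let $z$ be its smallest vertex and $s=\lceil c(x,z)\rceil$. Then $x$ is counted by $\alpha_s(z)$ and $y$ by $\beta_s(z)$. The number of pairs is therefore at most $\sum_s\sum_z\alpha_s(z)\beta_s(z)$.

Since $\alpha_s(z)\le e^s$ and $\sum_z\alpha_s(z)\le W|A|$, we have $\sum_z\alpha_s(z)^2\le e^sW|A|$. Similarly, $\sum_z\beta_s(z)^2\le e^{L+1-s}W|A'|$. The Cauchy–Schwarz inequality completes the proof. ∎

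**Proposition 2.10 (Small sets).** *Assume Condition 2.2. Let $S\supseteq S_\Delta$ be a rule, with lifts $S_n$, such that a.s. all finite subgraphs of $G-S$ have $\operatorname{wcol}_k\le W$. For every $\varepsilon>0$, there is a $\delta>0$ such that whp there is a set $Y_n$ with $|Y_n|\le\varepsilon n$ and the following property.*

*For every cost, every $L\ge0$, and all $A,A'$ with $|A|\le\delta n$, the number of pairs in $A\times A'$ joined in $G_n-S_n-Y_n$ by an $L$-tight walk of at most $k$ steps is at most*
$$
(L+2)\,e^{(L+1)/2}\,W\sqrt{|A||A'|}+\varepsilon|A|.\tag{2.2}
$$

*Proof.* The number $D=\Delta^{k+1}$ bounds the size of every $k$-neighbourhood in $G_n-S_n$. Apply Condition 2.2 with $\varepsilon/(2D^3)$ to obtain $\delta'$, $K$ and $Y_n$. Add to $Y_n$ every vertex that lies in a connected subgraph of $G_n-S_n$ with at most $K$ vertices and $\operatorname{wcol}_k>W$. By local convergence, the added set is negligible.

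Put $\delta=\delta'/D$, and let $N$ be the $k$-neighbourhood of $A$ in $G_n-S_n-Y_n$. It contains all the walks in question, and $|N|\le D|A|\le\delta'n$. Thus, there is a set $Z$ with $|Z|\le\varepsilon|A|/D^2$ such that $G_n[N\setminus Z]$ has components of size at most $K$. This graph has $\operatorname{wcol}_k\le W$, so Lemma 2.9 counts the pairs joined by a tight walk avoiding $Z$. At most $D^2|Z|$ pairs are joined by a walk meeting $Z$. ∎

### 2.4. Typical distances

We call $r$ *generic* if a.s. no path in $G$ has length exactly $r$. All but countably many $r$ are generic. For generic $r$ and $S\supseteq S_\Delta$, the empirical law of $|B_r^{G_n-S_n}(v)|$ converges to the law of $|B_r^{G-S}(o)|$.

In a graph whose edges have length at most $\Delta<r$,
$$
\sup_v|B_r(v)|\le M\quad\Longrightarrow\quad\sup_v|B_t(v)|\le M^{1+t/(r-\Delta)}\ \text{ for all }t.\tag{2.3}
$$
This follows by cutting a path greedily into pieces of length at most $r$.

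The main step shows that regular growth at one scale persists up to linear size:

**Proposition 2.11 (One scale suffices).** *Assume Conditions 2.1 and 2.2. Let $0<\eta<g/8$, let $r\ge r_0(g,\eta)$ be generic, and let $S\supseteq S_\Delta$ be a rule. With $k=\lceil r\Delta\rceil$, suppose that*

*(i) a.s. $|B_t^{G-S}(o)|\le e^{gt+\eta r}$ for all $t\le r+1$;*

*(ii) $\mathbb E|B_r^{G-S}(o)|\ge e^{(g-\eta)r}$;*

*(iii) a.s. all finite subgraphs of $G-S$ have $\operatorname{wcol}_k\le e^{\eta r}$.*

*Then whp $\operatorname{dist}_{G_n}(o_1,o_2)\le(\log n)/(g-8\eta)$.*

*Proof.* Put $D=\Delta^{k+1}$, and apply Proposition 2.10 with $\varepsilon=1/(8D^2)$. Choose finitely many generic radii in $[0,r+1]$, with one in every interval $[t,t+1]$ for $0\le t\le r$. From $G_n-S_n$, delete $Y_n$ and the negligible set of vertices that violate the bound in (i) at one of these radii. Call the result $H$.

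Set $c(x,z)=g(\operatorname{dist}_H(x,z)+1)+\eta r$ when $\operatorname{dist}_H(x,z)\le r$, and $c(x,z)=\infty$ otherwise. This is a cost. Every geodesic of $H$ of length at most $r$ has at most $k$ steps, and is $L$-tight with $L=g(r+2)+2\eta r$.

**A core.** Let $m=e^{(g-\eta)r}/4$. Deleting one vertex from $G_n-S_n$ destroys at most $D^2$ ordered pairs at distance at most $r$. By (ii), whp at least $2mn$ such pairs remain in $H$.

Repeatedly discard a vertex that has fewer than $m$ undiscarded vertices within distance $r$, where distances are always measured in $H$. Each step removes fewer than $2m$ ordered pairs. The procedure therefore stops at a nonempty set $U$ with $|B_r^H(u)\cap U|\ge m$ for all $u\in U$.

**Growth inside the core.** Let $A\subseteq U$ with $|A|\le\delta n$, and let $A'$ consist of the vertices of $U$ within $H$-distance $r$ of $A$. At least $m|A|$ pairs in $A\times A'$ are joined by a tight walk. Since $\varepsilon\le m/2$, (2.2) gives
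$$
\frac{|A'|}{|A|}\ge\frac{m^2}{4(L+2)^2e^{L+1}e^{2\eta r}}=\frac{e^{(g-6\eta)r}}{64(L+2)^2e^{2g+1}}\ge e^{(g-7\eta)r},
$$
where the last inequality defines $r_0$. Iterating from $A=\{u\}$ shows that every $u\in U$ has more than $\delta n$ vertices of $U$ within distance $R=(\log n)/(g-7\eta)$.

**Completion.** Apply Lemma 2.8(b) with any $\varepsilon'<\delta$. All but $\varepsilon'n$ vertices of $\mathscr C_{\max}$ are within distance $K$ of some $u\in U$. For each such $u$, all but $\varepsilon'n$ vertices of $\mathscr C_{\max}$ are within distance $K$ of $B_R(u)$. Hence $\operatorname{dist}(o_1,o_2)\le R+2K$ with probability $1-O(\varepsilon')-o(1)$. Since $\varepsilon'$ is arbitrary, the claim follows. ∎

*Proof of Theorem 2.5.* We treat the three claims in turn.

**Positivity.** Suppose that $\gamma=0$, and fix $\varepsilon>0$. Choose first $\Delta$, and then a rule $S\supseteq S_\Delta$ of density below $\varepsilon$ with $\operatorname{gr}(S)<\Delta^{-1}\log(1+\varepsilon)$. For some $k$, all $k$-neighbourhoods in $G-S$ have size below $(1+\varepsilon)^k$. After a negligible deletion, the same holds in $G_n-S_n$.

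Take a vertex $v$ and an $i<k$ with $|N_{i+1}(v)|\le(1+\varepsilon)|N_i(v)|$. Delete $N_{i+1}(v)\setminus N_i(v)$, set $N_i(v)$ aside, and repeat in the remaining graph. In total, whp at most $2\varepsilon n$ deletions leave only bounded components. Letting $\varepsilon\downarrow0$ slowly contradicts Condition 2.1.

**The upper bound.** Viewing deleted vertices as isolated, a negligible deletion preserves the limit and all three conditions. It thus suffices to treat $G_n$ itself.

Fix $0<\lambda<\gamma$. Choose a continuity point $\varepsilon$ of the monotone function $g(\cdot)$ with $g:=g(\varepsilon)>\lambda$, and put $\eta=(g-\lambda)/8$. Choose $\kappa>0$ with $g(\varepsilon+2\kappa)>g-\eta/3$. For large $\Delta$, there is a rule $S\supseteq S_\Delta\cup\{w>\Delta\}$ of density at most $\varepsilon+\kappa$ with $\operatorname{gr}(S)<g+\eta/2$. Then (i) and (iii) of Proposition 2.11 hold for all large $r$. Further, for all large $r$,
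$$
\mu\big(|B_r^{G-S}(o)|>e^{(g-\eta/2)r}\big)>\kappa .
$$
Otherwise, we could add these vertices to $S$. By (2.3), this would give a rule of density at most $\varepsilon+2\kappa$ and growth at most $(g-\eta/2)r/(r-\Delta)<g-\eta/3$, contrary to the choice of $\kappa$. Thus, (ii) holds for large $r$ as well. Proposition 2.11 gives $\operatorname{dist}(o_1,o_2)\le(\log n)/\lambda$ whp, which proves (a).

**The lower bound.** We may assume that $\gamma<\infty$. For each $j$, choose $\Delta$ and a rule $S\supseteq S_\Delta$ of density below $1/j$ with $\operatorname{gr}(S)<\gamma+1/j$. Choose a generic $r$ such that a.s. $|B_r^{G-S}(o)|\le e^{(\gamma+2/j)(r-\Delta)}$. Delete from $G_n$ the lift of $S$, and then the negligible set of vertices that violate this bound. By (2.3), all remaining balls satisfy $|B_t(v)|\le C_je^{(\gamma+2/j)t}$.

Letting $j\to\infty$ slowly gives negligible $S_n$ such that, for each $b<1/\gamma$, all balls of radius $b\log n$ in $G_n-S_n$ have size $o(n)$. Together with (a), this proves (b). The final assertion follows from (a) and (b), since deletions can only increase distances. ∎

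When ball sizes are not dominated by rare events, $\gamma$ is the familiar growth rate:

**Corollary 2.12 (Identification of the constant).** *Assume Conditions 2.1–2.3, with unit lengths, and with $w$ and the degrees of $G$ bounded. If $\mathbb E|B_r(o)|^q=e^{(q\nu+o(1))r}$ for every integer $q\ge1$, then $\gamma=\nu$.*

*Proof.* By Markov's inequality, the rule $\{|B_r|>e^{(\nu+\eta)r}\}$ has vanishing density. Hence $0<\gamma\le\nu$ by (2.3).

Conversely, let $\Delta$ exceed all degrees, and let $S$ select the vertices with $|B_t|>e^{\nu t+\eta r}$ for some integer $t\le r+1$. For every $q$, its density is at most $e^{-q\eta r/2}$ when $r$ is large. By mass transport,
$$\mathbb E|B_r^{G-S}(o)|\ge\mathbb E|B_r(o)|-\Delta^{2r+2}\mu(o\in S).$$
Taking $q$ large, we see that Proposition 2.11 applies with $g=\nu$. Applying it to the graphs in Theorem 2.5(b) gives $\gamma\ge\nu-8\eta$. ∎

### 2.5. The mixing time

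In this section, we work under the assumptions of Theorem 2.6. We write $\mathbf P$ and $\mathbf E$ for the walk on $G_n$ with $X_0\sim\pi$, conditionally on $G_n$. Uniform integrability has three consequences:

- whp the total degree is at most $Cn$;
- for every $\varepsilon>0$, there is a $\delta>0$ such that whp all sets of at most $\delta n$ vertices have $\pi$-measure at most $\varepsilon$;
- $\mathbf E$ converges in probability to $\widehat{\mathbb E}$ on bounded functions of finitely many steps and a finite neighbourhood of $X_0$.

**Lemma 2.13 (Entropy of the limit).** *We have $-r^{-1}\log P^r(o,X_r)\to h$, both $\widehat{\mathbb P}$-a.s. and in $L^1$, and $0<h<\infty$.*

*Proof.* We first show that $\widehat{\mathbb P}$ is ergodic. Suppose that $S\subseteq\{|G|=\infty\}$ is invariant under moving the root, with $0<\mu(S)<\zeta$. Its lifts have negligible vertex boundary. After deleting this boundary, every component lies inside or outside the lift. It thus has at most $(\max\{\mu(S),\zeta-\mu(S)\}+o_{\mathbb P}(1))n$ vertices, which contradicts Condition 2.1. By [2, Section 4], the graph seen from the walk is therefore stationary, reversible and ergodic.

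The variables $-\log P^{t-s}(X_s,X_t)$ are subadditive, and
$$
0\le-\log P^r(X_0,X_r)\le\sum_{s<r}\log(2\deg X_s).\tag{2.4}
$$
The right-hand side is integrable, so Kingman's theorem gives the convergence and $h<\infty$.

Suppose that $h=0$. The increment of $\widehat{\mathbb E}[-\log P^r(o,X_r)]$ from $r$ to $r+1$ is the mean relative entropy of $P^r(X_1,\cdot)$ with respect to $P^{r+1}(X_0,\cdot)$. By Pinsker's inequality, and since $X_1=X_0$ with probability at least $1/2$, for every $\varepsilon>0$ there is an $r$ with
$$\widehat{\mathbb E}\|P^r(X_0,\cdot)-P^r(X_1,\cdot)\|_{\rm TV}<\varepsilon.$$
Whp the same holds under $\mathbf E$.

We now use correlated sampling, as in [25]. Take independent standard exponentials $E_z$, and let $\phi(x)$ be the vertex $z$ that minimises $E_z/P^r(x,z)$. Two laws $p,p'$ both select $z$ with probability at least $\min(p_z,p'_z)/\sum_u\max(p_u,p'_u)$. They thus disagree with probability at most $2\|p-p'\|_{\rm TV}$, so some outcome has $\mathbf P(\phi(X_0)\ne\phi(X_1))\le2\varepsilon$. Hence deleting $O(\varepsilon n)$ vertices splits $\mathscr C_{\max}$ into subsets of $r$-neighbourhoods, which have size $o(n)$ by (2.1). This contradicts Condition 2.1. ∎

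We follow the walk through its log-density
$$F_t=\log\frac{P^t(X_0,X_t)}{\pi(X_t)}.$$
Given $X_0$, the reversed walk steps from $y$ at time $t+1$ to $x$ with probability $P^t(X_0,x)P(x,y)/P^{t+1}(X_0,y)$. Since $\pi P=\pi$, the process $e^{-F_t}$ is a supermartingale in reversed time. Therefore, for $s<t$ and $b>0$,
$$
\mathbf E(F_t-F_s)_+\le\mathbf Ee^{F_t-F_s}\le1,\qquad \mathbf P\Big(\min_{s\le t}F_s\le F_t-b\Big)\le e^{-b}.\tag{2.5}
$$
The counting inequality shows that $F_t$ decreases at the local rate at *all* times, until it is bounded:

**Proposition 2.14 (Uniform decay of the density).** *For $0<\eta<h/13$, there are $r\ge1/\eta$ and $K>0$ such that whp, for all $t\ge0$,*
$$
\mathbf P\big(F_t\ge K,\ F_{t+r}-F_t>-(h-13\eta)r\big)\le5\eta.\tag{2.6}
$$

*Proof.* **Typical blocks.** Consider the following bounds on a walk $(x_0,\dots,x_r)$, for all $s\le r$:
$$
P^r(x_0,x_r)\le e^{-(h-\eta)r},\qquad P^s(x_s,x_0)\ge e^{-hs-\eta r},\qquad P^{r-s}(x_s,x_r)\ge e^{-h(r-s)-\eta r}.\tag{2.7}
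$$
Their joint $\widehat{\mathbb P}$-probability tends to one as $r\to\infty$. The first bound follows from Lemma 2.13. So does the second, since $P^s(x_s,x_0)=P^s(x_0,x_s)\deg(x_0)/\deg(x_s)$ and $\log\deg X_s=o(s)$ a.s. The third is the second for the reversed walk.

Put $\Delta=e^{\eta r}$ and $S=S_\Delta\cup\{w>\Delta\}$. Our moment assumptions give $r\,\widehat{\mathbb P}(o\in S)\to0$. Fix $r$ large, and apply Proposition 2.10 with $k=r$, $W=e^{2\eta r}\ge\Delta f(r)$ and a small $\varepsilon$. Call a walk of $r$ steps in $G_n$ *typical* if it satisfies (2.7) and avoids $S_n\cup Y_n$. By stationarity, whp the block $(X_t,\dots,X_{t+r})$ is typical with $\mathbf P$-probability at least $1-4\eta$, for every $t$.

The function
$$c(x,z)=-\log\Big(\frac1{r+1}\sum_{s=0}^rP^s(z,x)\Big)$$
is a cost. By (2.7), typical walks are $L$-tight with $L=(h+2\eta)r+2\log(r+1)$. Let $\mathcal T$ be the set of their pairs of endpoints. As $r$ is large, (2.2) yields
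$$
|\mathcal T\cap(A\times A')|\le e^{(h/2+4\eta)r}\sqrt{|A||A'|}+\varepsilon|A|\qquad\text{whenever }|A|\le\delta n.\tag{2.8}
$$

**Level sets.** Fix $t$, condition on $X_0=v$, and write $p=P^t(v,\cdot)$ and $p'=P^{t+r}(v,\cdot)$. For integers $j\ge0$, let
$$
A_j=\{x:e^{-j-1}<p(x)\le e^{-j}\},\qquad A_j'=\{y:p'(y)\ge e^{-j-1-(h-12\eta)r}\}.
$$
Since $p$ and $p'$ are probability measures,
$$
\sum_je^{-j}|A_j|\le e,\qquad\sum_je^{-j}|A'_j|\le2e\cdot e^{(h-12\eta)r}.\tag{2.9}
$$
Choose $K$ so that $F_t\ge K$ implies $p(X_t)\ge e/(\delta n)$. Then the set $A_j$ containing $X_t$ has at most $\delta n$ elements. Suppose that the block is typical and that the event in (2.6) occurs. Degrees along the block are below $e^{\eta r}$, so $p'(X_{t+r})\ge e^{-(h-12\eta)r}p(X_t)$. Hence $X_{t+r}\in A'_j$.

By the first bound in (2.7), the conditional probability of this is at most
$$
\sum_{j:\,|A_j|\le\delta n}e^{-j}e^{-(h-\eta)r}\,|\mathcal T\cap(A_j\times A'_j)|\le4e^{-\eta r}+3\varepsilon,
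$$
where we used (2.8), (2.9) and Cauchy–Schwarz. The right-hand side is at most $\eta$ for large $r$ and small $\varepsilon$. Averaging over $v$ proves (2.6). ∎

*Proof of Theorem 2.6.* Let $d(t)=\sum_v\pi(v)\|P^t(v,\cdot)-\pi\|_{\rm TV}$. Whp the law of $o_1$ is at most a constant times $\pi$. It thus suffices to show that, for small $\varepsilon>0$, $d(t)\xrightarrow{\mathbb P}1$ at $t=\lfloor(1-\varepsilon)(\log n)/h\rfloor$ and $d(t)\xrightarrow{\mathbb P}0$ at $t=\lceil(1+2\varepsilon)(\log n)/h\rceil$. Below, constants in $O(\cdot)$ depend only on $\varepsilon$ and $h$.

**The lower bound.** Fix $\eta>0$ and put $\xi_j=-\log P^r(X_{jr},X_{(j+1)r})$. By Lemma 2.13, (2.4) and uniform integrability, there is an $r$ such that whp $\mathbf E|\xi_0-hr|\le\eta r$. Let $t$ be the first multiple of $r$ above $(1-\varepsilon)(\log n)/h$. Since $-\log P^t(X_0,X_t)\le\sum_{j<t/r}\xi_j$, Markov's inequality gives
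$$
\mathbf P\big(P^t(X_0,X_t)<n^{-1+\varepsilon/2}\big)=O(\eta).
$$
For each $v$, the set $\{y:P^t(v,y)\ge n^{-1+\varepsilon/2}\}$ has $o(n)$ elements, and hence $\pi$-measure $o_{\mathbb P}(1)$. Thus, whp $d(t)\ge1-O(\eta)$.

**Reaching bounded density.** Take $\eta$ small, and take $r,K$ from Proposition 2.14. Let $T=Jr$ be the first multiple of $r$ above $(1+\varepsilon)(\log n)/h$. Let $N$ count the $j<J$ for which the event in (2.6) occurs at time $jr$, and let $Q=\sum_{j<J}(F_{(j+1)r}-F_{jr})_+$. If $F_{jr}\ge K$ for all $j\le J$, then
$$
0\le F_T\le\log(Cn)-(h-13\eta)r(J-N)+Q,
$$
so that $hrN+Q\ge\frac\varepsilon2\log n$. On the other hand, (2.5) and (2.6) give $\mathbf E[hrN+Q]\le(5h+1)\eta T$. Hence $\mathbf P(\min_{s\le T}F_s\ge K)=O(\eta)$. With $M=e^K/\eta$, the second bound in (2.5) now gives
$$
\mathbf P(F_T>\log M)=O(\eta).\tag{2.10}
$$

**Smoothing.** We claim that there is an $s=s(\eta)$ such that, with probability at least $1-\eta-o(1)$,
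$$
\|P^s\varphi-\pi(\varphi)\|_{L^1(\pi)}\le\eta\qquad\text{for all }0\le\varphi\le M.\tag{2.11}
$$
Let $\psi=P^s\varphi$ and $b=\pi(\varphi)$. If (2.11) fails, then both $\{\psi>b+\eta/4\}$ and $\{\psi<b-\eta/4\}$ have $\pi$-measure at least $\eta/(4M)$, and so have linear size. By Lemma 2.8(a), with the required probability, each level set between them has at least $\delta n$ boundary edges, where $\delta$ does not depend on $s$. Integrating over the levels gives $\sum_{\{x,y\}\in E}|\psi(x)-\psi(y)|\ge\delta\eta n/2$. By Cauchy–Schwarz,
$$\langle\psi,(I-P)\psi\rangle_\pi\ge\big(\delta\eta/(2C)\big)^2.$$
The spectrum of $P$ lies in $[0,1]$, so the left-hand side is at most $M^2/(2s+1)$. This is a contradiction for large $s$, and proves the claim.

Finally, apply (2.11) to $\varphi=u\mathbf 1_{\{u\le M\}}$, where $u=P^T(v,\cdot)/\pi$. By (2.10), the discarded mass is $O(\eta)$ on average over $v$. Hence $d(T+s)=O(\eta)$, as required. ∎

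## 3. Applications to clustering, percolation and random maps

In this section, we verify our conditions in models whose local limits are not trees. We treat graphs with clustering in Section 3.1, percolation in Section 3.2, and maps in Section 3.3. The conditions do not involve edge lengths, so that Theorem 2.5 applies in each case with, for example, i.i.d. positive lengths.

### 3.1. Graphs with clustering

Condition 2.2 holds for mean-field graphs, and survives arbitrary modifications of bounded range:

**Lemma 3.1 (Checking Condition 2.2).** *Let $H_n$ be a random graph on $\Theta(n)$ vertices.*

*(a) Suppose that $\mathbb P(F\subseteq H_n)\le(C/n)^{|E(F)|}$ for all simple graphs $F$ on $V(H_n)$ with at most $n/C$ edges. Then $H_n$ satisfies Condition 2.2.*

*(b) Suppose that $H_n$ converges locally in probability and satisfies Condition 2.2. Let $V(G_n)\subseteq V(H_n)$, and let every edge of $G_n$ join vertices within $\rho$ edges in $H_n$. Then $G_n$ satisfies Condition 2.2.*

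*Proof.* (a) Loops and parallel edges can be ignored. By a union bound, the probability that some set of $s\le\delta n$ vertices spans at least $(1+\varepsilon)s$ edges is at most $\sum_{s\le\delta n}(C'(s/n)^\varepsilon)^s$. This is $o(1)$ for small $\delta$.

Consider a component of a small set, with $s>1/\varepsilon$ vertices. It becomes a forest after deleting at most $2\varepsilon s$ vertices. A further $\varepsilon s$ deletions leave pieces of size at most $1/\varepsilon$: repeatedly delete a deepest vertex whose remaining subtree has at least $1/\varepsilon$ vertices.

(b) Apply Condition 2.2 to $H_n$ with parameter $\varepsilon'$, to obtain $Y_n$. Let $Y_n'$ be the $\rho$-neighbourhood in $H_n$ of $Y_n$ and of the vertices of degree at least $\Delta$. By (2.1), whp $|Y_n'|\le\varepsilon n$ when $\Delta$ is large and $\varepsilon'$ is small.

Let $A$ be a small set avoiding $Y'_n$, and put $D=\Delta^{\rho+1}$. Its $\rho$-neighbourhood $N$ in $H_n$ avoids $Y_n$, and has size at most $D|A|$. Thus, some $Z$ with $|Z|\le\varepsilon'D|A|$ splits $H_n[N]$ into bounded pieces. Delete the at most $\varepsilon'D^2|A|$ vertices of $A$ that are within $\rho$ edges of $Z$. Every remaining edge of $G_n[A]$ has both ends in one piece. ∎

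The *triadic closure* of a graph joins each pair at distance two independently with a fixed probability. In the *random intersection graph*, each of $n$ vertices joins each of $\lfloor\beta n\rfloor$ groups independently with probability $c/n$, and vertices are adjacent when they share a group.

**Corollary 3.2 (Distances and cutoff with clustering).** *Theorems 2.5 and 2.6 apply to the triadic closure of $G(n,c/n)$ for $c>1$, and to the random intersection graph for $\beta c^2>1$.*

*Proof.* Let $H_n$ be $G(n,c/n)$ or the bipartite membership graph, respectively. It converges locally to a Poisson branching process, and $G_n$ inherits local convergence. Lemma 3.1 gives Condition 2.2, and Lemma 2.4(b) gives Condition 2.3. The moment assumptions hold because neighbourhood sizes in $H_n$ have bounded moments.

By the stability theorem [8, Theorem 3.9], a negligible deletion removes only $o_{\mathbb P}(n)$ vertices from the giant of $H_n$. Vertices of $G_n$ that are connected in $H_n-S_n$ are connected in $G_n-S_n$. This gives Condition 2.1. ∎

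When no triangles are closed, this recovers the cutoff from a typical vertex proved in [7], without the window obtained there.

### 3.2. Percolation

Let $H_n$ have bounded degrees and converge locally in probability to an a.s. infinite graph. Let $H_n(p)$ be obtained by keeping each edge independently with probability $p$, and let $\theta(p)$ be the survival probability of its local limit. We call $p$ *regular* if $\theta(p)>0$ and $\theta$ is continuous at $p$. All but countably many $p$ with $\theta(p)>0$ are regular.

**Proposition 3.3 (Percolation preserves the conditions).** *If $H_n$ satisfies Conditions 2.1–2.3 with $w$ bounded, then so does $H_n(p)$ for every regular $p$.*

*Proof.* Only Condition 2.1 needs proof. We use the sprinkling argument of [3]. Fix a small $\varepsilon>0$, and $p'<p$ with $\theta(p')>\theta(p)-\varepsilon$. Partition the components of $H_n(p')$ of size at least $k$ into connected *blocks* of size between $k$ and $2\Delta k$, where $\Delta$ bounds the degrees. Whp the blocks cover at least $(\theta(p)-2\varepsilon)n$ vertices.

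Work on the event in Lemma 2.8 for $H_n$, with parameter $\varepsilon/2$. Split the blocks into two classes of at least $\varepsilon n$ vertices each. By Menger's theorem, the classes are joined by $\delta n$ disjoint paths in $H_n$, at least $\delta n/2$ of which have at most $2/\delta$ vertices. Raising $p'$ to $p$ opens at least $cn$ of these, except with probability $e^{-cn}$, where $c>0$ does not depend on $k$. There are at most $2^{n/k}$ splittings. For large $k$, whp this therefore happens for all of them.

A negligible deletion damages only $o(n)$ blocks and paths. Thus, the intact blocks cannot be split into two mutually disconnected classes of at least $\varepsilon n$ vertices each. Some remaining component therefore has at least $(\theta(p)-4\varepsilon)n$ vertices. ∎

For quotients of a transitive graph, we can dispense with the deletion in Theorem 2.5(b):

**Theorem 3.4 (Chemical distances).** *In Proposition 3.3, suppose that the limit of $H_n$ is a fixed transitive graph $\mathbb G$ that covers every $H_n$. Let $p$ be regular, and let $B_r(o)$ be the ball in the percolation cluster of $o$ in $\mathbb G$. Then*
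$$
\frac{\operatorname{dist}_{H_n(p)}(o_1,o_2)}{\log n}\xrightarrow{\mathbb P}\frac1\nu,\qquad\text{where}\quad\nu=\lim_{r\to\infty}\frac1r\log\mathbb E_p|B_r(o)|.
$$

*Proof.* By the BK inequality, $\mathbb E_p|B_r|$ is submultiplicative, so that $\nu$ exists. We bound higher moments by the tree-graph method [1]. The paths from $o$ to $q$ points of $B_r(o)$ in a breadth-first tree decompose into at most $2q$ edge-disjoint open paths, of total length at most $qr$. Summing over the shapes and lengths with the BK inequality gives $\mathbb E_p|B_r|^q\le e^{(q\nu+o(1))r}$. Jensen's inequality gives the reverse bound. Hence $\gamma=\nu$ by Corollary 2.12, and Theorem 2.5(a) gives the upper bound.

For the lower bound, explore the cluster of a vertex in $H_n(p)$ breadth-first, and lift the exploration to $\mathbb G$, as in [6]. Distinct edges have distinct lifts, so the expected size of a ball of radius $t$ is at most $\mathbb E_p|B_t(o)|$. This is $o(n)$ for $t\le(1-\varepsilon)(\log n)/\nu$. ∎

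For example, take a random $d$-regular graph with $d\ge3$, and add an edge for each non-backtracking path of length two. The result is whp an expander, and is covered by the square of the $d$-regular tree. By Lemmas 2.4 and 3.1, Theorem 3.4 applies to it.

### 3.3. Maps of high genus

Let $M_n$ be a uniform rooted cubic map with $2n$ vertices and genus $g_n$, where $g_n/n\to\vartheta\in(0,1/2)$. Equivalently, $M_n$ is the dual of a uniform triangulation. By Budzinski and Louf [12], it converges locally to the dual of a planar stochastic hyperbolic triangulation. This limit is ergodic [13], so the convergence holds in probability. The limit is planar and has one end, so it is far from a tree.

**Theorem 3.5 (Distances and cutoff on maps).** *The maps $M_n$ satisfy Conditions 2.1–2.3. Consequently, Theorems 2.5 and 2.6 apply to $M_n$, and to the giant of $M_n(p)$ for every regular $p$.*

Condition 2.3 follows from Lemma 2.4(a). We check the other two conditions in Appendix A. The claim on $M_n(p)$ then follows from Proposition 3.3.

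## 4. Discussion and open problems

**Relations to the literature.** Lemma 2.9 is a version, for irregular graphs, of Haagerup's inequality for free groups [17]. The smallest vertex of a walk plays the role of the last common ancestor in a tree.

Distances and cutoff were derived from spectral assumptions for Ramanujan graphs by Lubetzky and Peres [29]. Ozawa [30] gave an entropic proof of their cutoff result. Bordenave and Lacoin [9] treated graphs covered by a fixed graph, using the rapid decay property, and Altschuler [4] treats long-range expanders. Our results need no spectral assumption, and allow random, irregular limits.

Hyperfiniteness of small sets appears in measured group theory in the work of Frączyk [15] and of Grebík and Lutz [16]. Lions and Louf [27] find large expander subgraphs in high-genus triangulations, which is closely related to Condition 2.1 for $M_n$. The model-specific results [23, 26] include a lower bound on distances without any deletion, which Theorem 2.5 alone does not provide.

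**The deletion is needed.** Add to a random cubic graph one vertex adjacent to $\lfloor n/\log n\rfloor$ others. The limit and Conditions 2.1–2.3 are unaffected. By expansion, however, typical distances drop to $O(\log\log n)$.

**Expansion is not enough.** Condition 2.2 cannot be omitted, even for transitive expanders that converge to a tree. Let $a,b,c$ freely generate a subgroup of $\mathrm{SL}_2(\mathbb Z)$. Take distinct primes $p,q\to\infty$ with $\log q=o(\log p)$. Consider the Cayley graph of $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_q)$ with generators $(a,a)$, $(b,b)$ and $(1,c)$.

The first two generators already give expanders [10]. The limit is the $6$-regular tree, for which $\gamma=\log5$ and $h=\frac13\log5$. A ball of radius $t$ has at most $2\cdot3^t$ distinct first coordinates, so typical distances are at least $(1-o(1))\log n/\log3$. The lazy walk on the tree has speed $1/3$, so the mixing time is at least $(3-o(1))\log n/\log 3$. Both formulas in (1.1) fail.

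**Limits that are not tame.** We have not shown that Condition 2.3 is necessary. We expect some such condition to be needed, with lamplighter graphs over free groups as natural candidates for a counterexample. It would be interesting to characterise the limits for which Conditions 2.1 and 2.2 suffice.

**Finer asymptotics.** Our results are first order, and Theorem 2.6 concerns typical starting points. It would be of interest to find general conditions that determine the fluctuations of distances or the cutoff window.

## Appendix A. Further ingredients for maps of high genus

In this section, we complete the proof of Theorem 3.5.

### A.1. The giant is stable

A *bond* is a partition of the vertices of $M_n$ into two connected sets $A,A'$. Call the vertices of $A$ *$\beta$-isolated* if $|A'|\ge\sqrt n$ and at most $\beta\min(|A|,|A'|)$ edges cross the bond. We use the following result of Budzinski, Chapuy and Louf [11], in the form stated in [26, Section 2.3] and translated to the dual map. For every $\eta>0$, there is a $\beta>0$ such that, for large $n$, with probability at least $1-\eta$ fewer than $\eta n$ vertices are $\beta$-isolated. We work on this event, with $\eta<1/2$.

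Delete the $o(n)$ edges at a negligible set. Contract each resulting piece of $M_n$ to a vertex, weighted by its size. This gives a connected graph $Q$ with $o(n)$ edges and total weight $2n$. Following the heavier side in the block tree of $Q$, we arrive at one of two cases.

In the first case, there is a block each of whose vertices, together with everything attached to it outside the block, has weight at most $n$. A block can be ordered so that all its initial and final segments are connected. One of these cuts gives a bond with $o(n)$ edges and both sides of size at least $n/2$. This yields too many isolated vertices.

In the second case, there is a piece $C$ such that all components of $M_n-C$ have size at most $n$. Each of these components is one side of a bond. Those whose boundary exceeds $\beta$ times their size contain $o(n)$ vertices in total. The others consist of $\beta$-isolated vertices. Hence $|C|\ge(2-\eta-o(1))n$, which proves Condition 2.1.

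### A.2. Small sets have small genus

We use two enumeration results. First, the number $\tau(n,g)$ of rooted cubic maps with $2n$ vertices and genus $g$ satisfies
$$
\tau(n,g)=n^{2g}\exp\big(n\Phi(g/n)+o(n)\big)\tag{A.1}
$$
uniformly in $g$, where $\Phi$ is $C^1$ on $(0,1/2)$; see [12, Theorem 3] and [11]. Second, the number $u_i(m)$ of rooted one-face maps with $m$ edges and genus $i$ satisfies the Harer–Zagier recursion [18]
$$
(m+1)u_i(m)=(4m-2)u_i(m-1)+(2m-1)(m-1)(2m-3)u_{i-1}(m-2).
$$
By induction, $u_i(m)\le5^mm^{2i}$.

Each subgraph of $M_n$ inherits cyclic orders at its vertices, and we define its genus as the sum of the genera of its components. Fix $\varepsilon\in(0,1)$, and call a nonempty set $A$ *bad* if $M_n[A]$ has genus at least $\varepsilon|A|$. We claim that, for small $\delta<\varepsilon$, whp no bad set has size in $[\delta n,2\delta n]$.

**A surgery.** Let $A$ be such a set, and put $j=\lceil\varepsilon\delta n\rceil$. Delete edges of $M_n[A]$ until the genus equals $j$. Then delete edges that border two distinct faces, for as long as possible, and discard the components of genus zero. We obtain $c\le j$ one-face maps of total genus $j$.

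A component with $v$ vertices and genus $i$ has $v-1+2i$ edges. It thus has $v+2-4i\ge1$ unused half-edges, which we call *legs*. Replace it by a cycle that bounds a new face and carries the same legs in the same cyclic order, one at each vertex. The result is a connected cubic map $M'$ with $2(n+c-2j)$ vertices and $c$ extra faces. By Euler's formula, its genus is $g_n-j$.

**Counting.** Root $M'$ arbitrarily. We recover $M_n$ from $M'$, one marked leg on each new cycle, the position of the root, and the list of replaced components. We view the latter as rooted one-face maps, with their legs as pendant edges. They have at most $m=6\delta n$ edges in total. Summing over their sizes and genera, there are at most $20^mm^{2j}$ lists. By (A.1),
$$\tau(n+c-2j,g_n-j)/\tau(n,g_n)\le n^{-2j}C^je^{o(n)}.$$
The probability that $A$ exists is therefore at most
$$
e^{o(n)}\binom{6n}{j}20^m\,m^{2j}\,n^{-2j}C^j\le e^{o(n)}\big(C'(\delta/\varepsilon)^{\varepsilon}\big)^{\delta n},
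$$
where $C,C'$ depend only on $\vartheta$. This vanishes for small $\delta$, which proves the claim.

**Completion.** Let $Y_n$ be the union of a maximal family of disjoint bad sets of size at most $\delta n$. A disjoint union of bad sets is bad, so the claim gives $|Y_n|<\delta n$. By maximality, every nonempty $A$ that avoids $Y_n$ and has $|A|\le\delta n$ spans a graph of genus below $\varepsilon|A|$.

By [14], a graph of bounded degree with $s$ vertices and genus $i$ becomes planar after deleting $O(\sqrt{is})$ edges. By [28], a planar graph splits into pieces of size $O(\varepsilon^{-2})$ after deleting a proportion $\varepsilon$ of its vertices. Thus, $O(\sqrt\varepsilon)|A|$ deletions split $M_n[A]$ into bounded pieces. This proves Condition 2.2. ∎
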